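\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\ReLU}{\operatorname{ReLU}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\poly}{\operatorname{poly}}

\title{Exponential lower bounds for learning bias-free\\ ReLU networks with one hidden layer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this work, we study the complexity of learning a linear combination of $k$ bias-free ReLUs from Gaussian inputs.
When the coefficients are positive, this is possible in polynomial time.
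For arbitrary signs, the known algorithms take time exponential in $k$.
We show that exponential dependence on a power of $k$ is necessary, already for bounded weights and inverse polynomial error.
With exact labels, every statistical query algorithm needs $e^{\Omega(\sqrt{k})}$ queries or tolerance $e^{-\Omega(\sqrt{k})}$.
With Gaussian label noise, every algorithm needs time $2^{k^{1/2-o(1)}}$, assuming the exponential hardness of Learning With Errors (LWE) with binary secrets.
Under the polynomial hardness of LWE with polynomial modulus, no polynomial-time learner exists even if the labels are correct to $k^{1-\delta}$ bits, for any fixed $\delta>0$.
All three results rest on one planar network with geometrically spaced kinks.
\end{abstract}

\section{Introduction}

From tensor methods to the analysis of gradient descent, shallow networks with Gaussian inputs are a standard test case in the theory of learning. Much of the algorithmic literature concerns networks without biases,
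\begin{equation}\label{eq:network}
f(X)=\sum_{i=1}^k\lambda_i\ReLU(\langle w_i,X\rangle),\qquad \|w_i\|_2=1,\qquad \sum_{i=1}^k|\lambda_i|\le 1 .
\end{equation}
Here the learner sees independent inputs $X\sim N(0,I_d)$ with labels $f(X)$, possibly perturbed. The goal is to output any function $h$ with $\|h-f\|_{L^2}\le\varepsilon$. Nothing is assumed about the conditioning of the $w_i$.

Polynomially many samples determine $f$ to this accuracy, but the running time is another matter. Diakonikolas and Kane \cite{DK} gave an algorithm with complexity $(dk/\varepsilon)^{O(k)}$, improving on \cite{CDGKM}. They noted that no known obstacle rules out time $\poly(d,k,1/\varepsilon)$. For positive $\lambda_i$, Zheng \cite{Zheng} recently achieved polynomial time and left signed coefficients open. See \cite{FewNeg} for networks with few negative coefficients.

In this paper, we prove that the signed problem has complexity $\exp(k^{\Theta(1)})$ when $d$ and $1/\varepsilon$ are suitable polynomials in $k$. The lower bound is unconditional for statistical query (SQ) algorithms, and holds under a lattice assumption for all algorithms.

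There are two reasons why bias-free networks need an argument of their own. Firstly, they are positively homogeneous, so large labels carry information about the span of the $w_i$. Chen, Klivans and Meka \cite{CKM} used this to learn in time $\poly(d)\exp(\poly(k,1/\varepsilon))$. Hence hardness cannot come from the dimension alone. Secondly, the usual hard instances are periodic functions of one hidden coordinate, and these are far from homogeneous.

\textbf{Prior theory.}
For the class \eqref{eq:network}, the lower bounds in \cite{DKKZ,GGJKK} apply to \emph{correlational} queries, and the algorithm of \cite{CKM} circumvents them. Noise-free hardness for two hidden layers was shown in \cite{CGKM}, where the case of one hidden layer was posed as a problem. The closest earlier result is due to Li, Zadik and Zampetakis \cite{LZZ}. Building on \cite{BRST,SZB}, they proved that one hidden layer \emph{with biases} is hard to learn under Gaussian label noise of inverse polynomial size. For smaller noise $\sigma$, their reduction needs lattice problems to be hard to approximate within a factor $\poly(d,1/\sigma)$.

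\paragraph{Main contributions.}
Theorem~\ref{thm:sq} gives the lower bound $e^{\Omega(\sqrt k)}$ for arbitrary statistical queries on exact labels. Theorem~\ref{thm:lwe} reduces LWE in dimension $n$ to noisy learning at width $O(n^2\log n)$, with only polynomial overhead in time. Together, these results show that the exponential factors in \cite{CKM,DK} cannot be replaced by polynomial or quasi-polynomial ones.

Theorem~\ref{thm:bits} keeps the problem hard when the noise is as small as $2^{-k^{1-\delta}}$, and also when noise-free labels are rounded to this precision. The weights stay bounded, and the LWE modulus stays polynomial. This improves the noise range of \cite{LZZ} even if biases are allowed.

We do not determine the exact exponent: our lower bound has $\sqrt k$ where the upper bound of \cite{DK} has $k\log k$.

\section{Notation}\label{sec:notation}

\textbf{Networks and learners.}
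Write $\CF_{d,k}$ for the class \eqref{eq:network}. The \emph{total weight} of a sum of ReLUs with unit vectors $w_i$ is $\sum_i|\lambda_i|$. An algorithm \emph{learns to error $\varepsilon$} if for each $f\in\CF_{d,k}$ it outputs, with probability at least $2/3$, a function $h$ with $\|h-f\|_{L^2}\le\varepsilon$. Its running time includes the time for one evaluation of $h$. An SQ algorithm \cite{Kearns} with tolerance $\tau$ receives no samples. Instead it adaptively submits Borel functions $\psi(X,y)\in[-1,1]$, and receives their expectations up to an adversarial error $\tau$.

\smallskip

\textbf{Gaussians.}
The standard normal density is $\varphi$, and $\xi$ denotes an independent $N(0,1)$ variable. The orthonormal Hermite polynomials are $h_j=(-1)^j\varphi^{(j)}/(\sqrt{j!}\,\varphi)$. We split inputs as $X=(z,x)\in\R\times\R^n$. For a unit vector $v\in\R^n$, we abbreviate $u=\langle v,x\rangle$.

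\smallskip

\textbf{Other.}
Throughout, $n$ is sufficiently large, logarithms are natural, and $C$ is an absolute constant that may change from line to line. The Fourier transform is $\widehat H(\omega)=\int H(u)e^{-i\omega u}\,du$. Distances between distributions are in total variation. As usual, the reductions handle real numbers to polynomially many bits and stop rejection sampling after polynomially many trials. This costs $O(e^{-n})$ in total variation per sample.

\section{Hiding a direction with geometrically spaced kinks}\label{sec:construction}

In this section, we define the hard networks and state their basic properties. The construction has a parameter $\Gamma$, which will be $3\sqrt n$ or $2\sqrt{n\log n}$. We put $D:=\lceil16\Gamma^2\rceil$.

\textbf{The planar network.}
Let $t_j:=\sinh(j/D)$ for $j\in\Z$. Let $g:\R\to[-1,1]$ be the even function with $g(t_j)=(-1)^j$ that is linear between consecutive nodes. Put $N:=2nD$, and let $g_N$ equal $g$ on $[-t_N,t_N]$ and $1$ elsewhere. Define
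\begin{equation}\label{eq:F}
F(z,u):=|z|\,g_N(u/z),\qquad F(0,u):=0 .
\end{equation}
The visible coordinate $z$ sets the amplitude, and the hidden coordinate $u$ enters only through the oscillation. We call $z$ \emph{typical} if $e^{-n}\le|z|\le\sqrt{2n}$. Since $t_N=\sinh(2n)$,
\begin{equation}\label{eq:typical}
F(z,u)=|z|\,g(u/z)\quad\text{if $z$ is typical and }|u|\le\sqrt{2n}.
\end{equation}
For Gaussian $z$ and $u$, these conditions fail with probability at most $5e^{-n}$.

\begin{lemma}[Size of the network]\label{lem:size}
For each unit vector $v$, the function $(z,x)\mapsto F(z,\langle v,x\rangle)$ is a sum of at most $9nD$ bias-free ReLUs, of total weight at most $50nD^2$.
\end{lemma}

\begin{remark}
With evenly spaced kinks, the oscillation would stop at $|u/z|=\poly(k)$, and small values of $z$ would expose $v$ with inverse polynomial probability. Geometric spacing makes this event exponentially rare. It costs nothing in weight, because the slopes decrease as fast as the vectors $(-t_j,v)$ grow.
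\end{remark}

\textbf{Preparatory material about level sets.}
Set $\alpha:=\cosh\frac1{2D}$ and $\beta:=\sinh\frac1{2D}$. Then
\begin{equation}\label{eq:nu}
\nu(\ell):=\frac{D\alpha\beta}{\alpha^2-\ell^2\beta^2},\qquad \ell\in[-1,1],
\end{equation}
is an even probability density, as its integral is $2D\operatorname{artanh}(\beta/\alpha)=1$. It satisfies $\nu=\frac12+O(D^{-2})$. We write $Z$ for an independent variable with density $\nu$. Slowly varying functions of $u$ cannot tell $g(u/z)$ from $Z$, in the following sense.

\begin{definition}
An entire function $\chi$ is \emph{admissible} if, for all $a,b\in\R$,
\[
|\chi(a+ib)|\le\exp\left((|b|+\Gamma)^2-\tfrac14(|a|-\Gamma)_+^2\right).
\]
\end{definition}

\begin{lemma}[Equidistribution of level sets]\label{lem:equi}
Let $0<|z|\le\Gamma$, let $\chi$ be admissible, and let $\Phi$ be a bounded Borel function on $[-1,1]$. Then
\[
\left|\int\Phi(g(u/z))\,\chi(u)\,du-\E[\Phi(Z)]\int\chi(u)\,du\right|\le\|\Phi\|_\infty\,e^{-\Gamma^2}.
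\]
\end{lemma}

We apply this to two families. Let $W:=\mathbf 1_{[-\Gamma,\Gamma]}*\varphi$ be a smooth window.

\begin{lemma}\label{lem:admissible}
The functions $h_j\varphi$ for $j\le\Gamma^2$, and $W(u)e^{-i\omega u}$ for $|\omega|\le\Gamma$, are admissible.
\end{lemma}

Taking $\chi=\varphi$ and $\Phi(\ell)=|\ell|$, and using \eqref{eq:typical}, we get
\begin{equation}\label{eq:mean}
\E|F(z,u)|=\E|z|\cdot\E|Z|+o(1)\ge0.39 .
\end{equation}

\textbf{Preparatory material about LWE.}
Fix a modulus $q$ with $n<q\le\poly(n)$. Fix also an error distribution for which $\E\,e^{2\pi ie/q}$ is a known real number, at least $1/2$. A \emph{planted} sample with secret $s\in\{\pm1\}^n$ is a pair $(a,\langle a,s\rangle+e \bmod q)$, where $a$ is uniform in $\Z_q^n$. In a \emph{null} sample, the second entry is uniform and independent of $a$. The problem $\mathrm{LWE}_n$ is to distinguish planted samples with a uniformly random secret from null samples. The advantage of an algorithm is the difference of its two acceptance probabilities.

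For suitable polynomial $q$ and Gaussian errors, the polynomial hardness of $\mathrm{LWE}_n$ follows from that of standard LWE. Hence it follows from the worst-case hardness of approximating lattice problems within polynomial factors \cite{Regev,BLPRS,Micciancio,GVV}. The \emph{exponential hardness} assumption says that, for some such parameters, constant advantage requires time $2^{n^{1-o(1)}}$. See \cite{KF} for algorithms.

Gupte, Vafa and Vaikuntanathan \cite{GVV} converted LWE samples into samples with Gaussian inputs. We need an exact variant in which the frequency may change from one sample to the next.

\begin{lemma}[Fourier modes from LWE]\label{lem:mode}
There is a polynomial-time procedure which, given $\omega\in\R$ with $|\omega|\ge2\sqrt{n\log n}$ and access to samples, outputs $x\sim N(0,I_n)$ and $\zeta\in\mathbb C$ with $|\zeta|\le8$. For planted samples, $\E[\zeta\mid x]=e^{i\omega\langle s,x\rangle/\sqrt n}$. For null samples, $\E[\zeta\mid x]=0$.
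\end{lemma}

\section{Main results}\label{sec:main}

In this section, we state the three lower bounds. Section~\ref{sec:sq} is unconditional. Sections~\ref{sec:lwe} and~\ref{sec:bits} apply to all algorithms, by reduction from LWE.

\subsection{Statistical queries with exact labels}\label{sec:sq}

\begin{theorem}[Main statistical query result]\label{thm:sq}
There is a constant $c>0$ such that the following holds for all sufficiently large $k$ and all $d\ge\sqrt k$. Every SQ algorithm that learns $\CF_{d,k}$ to error $k^{-3}$ from exact labels makes more than $e^{c\sqrt k}$ queries, or uses tolerance less than $e^{-c\sqrt k}$.
\end{theorem}

The weight vectors of the hard networks span only two dimensions. One of these is the known coordinate $z$, and all of the difficulty lies in finding the other.

\begin{remark}
The queries in Theorem~\ref{thm:sq} need not be continuous in the label. For a finite class with exact real labels, such queries can identify the target by bisection \cite{VW}. We avoid this by drawing $v$ uniformly from the sphere.
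\end{remark}

\subsection{General algorithms with noisy labels}\label{sec:lwe}

\begin{theorem}[Main result on running time]\label{thm:lwe}
Let $d=n+1$, $k=\lceil600n^2\log n\rceil$ and $\varepsilon=n^{-5}/10$. Suppose that an algorithm learns $\CF_{d,k}$ to error $\varepsilon$ from labels $f(X)+\xi$ in time $T\le2^{n/4}$. Then $\mathrm{LWE}_n$ can be solved with advantage at least $1/2$ in time $T\cdot\poly(n)$.

In particular, under the exponential hardness of LWE, learning takes time $2^{k^{1/2-o(1)}}$.
\end{theorem}

The algorithm of \cite{DK} tolerates this noise. So for the parameters of Theorem~\ref{thm:lwe}, and under the same assumption, the complexity lies between $2^{k^{1/2-o(1)}}$ and $2^{O(k\log k)}$.

\subsection{General algorithms with nearly exact labels}\label{sec:bits}

By adding many copies of \eqref{eq:F} at geometrically increasing amplitudes, we can let the network supply almost all of the noise itself.

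\begin{theorem}[Main result on label precision]\label{thm:bits}
Fix $\delta\in(0,1)$ and an integer $r$ with $1<(r+13)(1-\delta)<r$. Let $d=n+1$, $k=n^{r+13}$, $\varepsilon=n^{-14}/10$ and $B=\lfloor k^{1-\delta}\rfloor$. Suppose that an algorithm learns $\CF_{d,k}$ to error $\varepsilon$ in time $T\le2^{n/4}$, in one of these two models:
\begin{enumerate}
\item the label is $f(X)+2^{-B}\xi$;
\item the label is $f(X)$, rounded to the nearest multiple of $2^{-B}$.
\end{enumerate}
Then $\mathrm{LWE}_n$ can be solved with advantage at least $\frac12n^{-r-10}$ in time $T\cdot\poly(n)$.
\end{theorem}

Every sufficiently large $r$ meets the condition, so we obtain the following.

\begin{corollary}
Assume that no polynomial-time algorithm solves $\mathrm{LWE}_n$ with non-negligible advantage. Then for each $\delta\in(0,1)$, no algorithm learns $\CF_{d,k}$ in time $\poly(d,k,1/\varepsilon)$, even from labels that are correct to $k^{1-\delta}$ bits.
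\end{corollary}

\section{Conclusion}

We showed that bias-free ReLU networks with one hidden layer and signed coefficients are exponentially hard to learn from Gaussian inputs. Theorem~\ref{thm:sq} proves this for statistical queries. Theorems~\ref{thm:lwe} and~\ref{thm:bits} extend hardness to all algorithms under LWE, down to exponentially small label errors. The width $\Theta(n^2)$ behind the exponent $1/2$ has a simple source: we cover about $n$ scales of the ratio $u/z$, with about $n$ kinks on each.

Two questions remain:
\begin{itemize}
\item What is the correct power of $k$ in the exponent? Networks with several hidden directions might share kinks between scales.
\item What happens for general algorithms when the labels have unlimited precision? Our reductions do not cover this case, and lattice basis reduction is known to exploit exact labels in related models \cite{SZB}.
\end{itemize}

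\appendix
\renewcommand{\theequation}{S.\arabic{equation}}
\setcounter{equation}{0}
\renewcommand{\thetheorem}{S.\arabic{theorem}}
\setcounter{theorem}{0}

\section*{\LARGE Supplementary material}

The appendices contain all of the proofs. Statements and equations that appear only here carry the prefix S.

\medskip

\textbf{Organization.}
\begin{itemize}
\item Section~\ref{app:overview}: Overview of main proofs
\item Section~\ref{app:lemmas}: Proofs of lemmas in Section~\ref{sec:construction}
\item Section~\ref{app:tools}: Technical tools for the main theorems
\item Sections~\ref{app:sq}, \ref{app:lwe} and \ref{app:bits}: Proofs of Theorems~\ref{thm:sq}, \ref{thm:lwe} and \ref{thm:bits}
\end{itemize}

\section{Overview of main proofs}\label{app:overview}

Each proof compares the true label $\rho F(z,\langle v,x\rangle)$ with the reference label $\rho|z|Z$, which does not involve $x$.

In the first step, we observe that each level set of $g(u/z)$ consists of two equally spaced grids in a hyperbolic coordinate. The trapezoidal rule is exponentially accurate on such grids, and this gives Lemma~\ref{lem:equi}. Thus the label depends on $u$ only through high Hermite degrees, and only through high frequencies.

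In the second step, we exploit these two descriptions. High degrees are invisible to a fixed query when $v$ is random. High frequencies can be drawn from LWE samples, one frequency at a time, provided the signal is small compared with the noise.

In the third step, we remove the need for large noise. Once many copies of $F$ have been replaced by reference labels, their sum contains a Gaussian summand. That summand is large enough to hide copies of twice the amplitude, so the argument can be repeated.

\section{Proofs of lemmas in Section~\ref{sec:construction}}\label{app:lemmas}

\subsection{Proof of Lemma~\ref{lem:size}}

\begin{proof}
Let $\delta_j$ be the jump of $g_N'$ at $t_j$, for $|j|\le N$. Since $g_N$ is constant near both infinities, $\sum_j\delta_j=0$. Since $g_N$ is even, $\sum_j\delta_jt_j=0$. The function $g_N(t)-\frac12\sum_j\delta_j|t-t_j|$ is affine, and it equals $1$ for $t>t_N$. Hence
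\[
F(z,u)=|z|+\frac12\sum_{|j|\le N}\delta_j\,|u-t_jz| .
\]
Each absolute value is a sum of two ReLUs, so there are $4N+4\le9nD$ units.

The two segments next to $t_j$ have length at least $\cosh(j/D)/(3D)$. Therefore $|\delta_j|\le12D/\cosh(j/D)$. The vector $(-t_j,v)$ has norm $\cosh(j/D)$. So the total weight is at most $2+12D(2N+1)\le50nD^2$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:equi}}

We use the following form of the trapezoidal rule \cite[Thm.~5.1]{TW}. Let $G$ be analytic in the strip $|\operatorname{Im}\theta|<\eta$ and tend to zero uniformly at infinity. Suppose $\int|G(\theta+i\eta')|\,d\theta\le M$ whenever $|\eta'|<\eta$. Then for all $\Delta>0$ and $\theta_*\in\R$,
\begin{equation}\label{eq:trapezoid}
\Big|\Delta\sum_{j\in\Z}G(\theta_*+j\Delta)-\int G\Big|\le\frac{2M}{e^{2\pi\eta/\Delta}-1}.
\end{equation}

\begin{proof}
Since $g$ is even, we may take $z>0$. Put $\theta_j:=(j+\frac12)/D$. The segment $[t_j,t_{j+1}]$ is parametrized by $t=\alpha\sinh\theta_j+\ell\beta\cosh\theta_j$ with $\ell\in[-1,1]$. On it, $g(t)=\ell$ if $j$ is odd and $g(t)=-\ell$ if $j$ is even. Define
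\[
G_\ell(\theta):=z\beta\cosh\theta\cdot\chi\big(z(\alpha\sinh\theta+\ell\beta\cosh\theta)\big).
\]
Changing variables on each segment gives
\[
\int\Phi(g(u/z))\chi(u)\,du=\int_{-1}^1\Phi(\ell)S(\ell)\,d\ell,\qquad
S(\ell):=\sum_{j\text{ odd}}G_\ell(\theta_j)+\sum_{j\text{ even}}G_{-\ell}(\theta_j).
\]
Both sums have step $2/D$.

\medskip\noindent
\underline{\textit{The main term}}: Write $\alpha\sinh\theta\pm\ell\beta\cosh\theta=A\sinh(\theta\pm\kappa)$. Here $A^2=\alpha^2-\ell^2\beta^2$, $\cosh\kappa=\alpha/A$ and $\sinh\kappa=\ell\beta/A$. Note that $1\le A\le2$ and $|\kappa|\le\frac1{2D}$. Shifting the variable in each integral,
\begin{align*}
\int(G_\ell+G_{-\ell})
&=z\beta\int\big(\cosh(\theta-\kappa)+\cosh(\theta+\kappa)\big)\,\chi(zA\sinh\theta)\,d\theta\\
&=\frac{2\beta\cosh\kappa}{A}\int\chi=\frac{2\alpha\beta}{A^2}\int\chi .
\end{align*}
By \eqref{eq:nu}, this means $\frac D2\int(G_\ell+G_{-\ell})=\nu(\ell)\int\chi$.

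\medskip\noindent
\underline{\textit{The error term}}: Let $\eta:=\arctan\frac18$ and $|\eta'|<\eta$. Write $zA\sinh(\theta+i\eta')=a+ib$, so that
\[
a=zA\sinh\theta\cos\eta',\qquad b=zA\cosh\theta\sin\eta' .
\]
Put $\varrho:=(|a|-\Gamma)_+$. From $\cosh\theta\le|\sinh\theta|+1$ and $zA\le2\Gamma$, we get $|b|\le(|a|+2\Gamma)/8\le(\varrho+3\Gamma)/8$. Hence $(|b|+\Gamma)^2\le\varrho^2/32+4\Gamma^2$, and admissibility gives
\[
|\chi(a+ib)|\le\exp(4\Gamma^2-\varrho^2/5).
\]
Moreover $|\cosh(\theta\mp\kappa+i\eta')|\le2\cosh\theta$ and $da=zA\cos\eta'\cosh\theta\,d\theta$. It follows that $G_{\pm\ell}$ satisfy the hypotheses of \eqref{eq:trapezoid} with $M=C\beta\Gamma e^{4\Gamma^2}$. Now $D\beta\le1$ and $\pi\eta D\ge6\Gamma^2$. Therefore
\[
\Big|S(\ell)-\nu(\ell)\int\chi\Big|\le\frac{2DM}{e^{\pi\eta D}-1}\le C\Gamma e^{-2\Gamma^2}\le\tfrac12e^{-\Gamma^2}.
\]
Integrating against $\Phi$ finishes the proof.
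\end{proof}

\subsection{Proof of Lemma~\ref{lem:admissible}}

\begin{proof}
On the circle of radius $\Gamma$ around $a+ib$, we have $|\varphi|\le\exp\big(\frac12(|b|+\Gamma)^2-\frac12(|a|-\Gamma)_+^2\big)$. By Cauchy's estimate, $|(h_j\varphi)(a+ib)|$ is at most $\sqrt{j!}\,\Gamma^{-j}$ times this bound. For $j\le\Gamma^2$, we have $\sqrt{j!}\le\Gamma^j$.

For the second family, use $|W(a+ib)|\le e^{b^2/2}W(a)$, $W(a)\le e^{-(|a|-\Gamma)_+^2/2}$ and $|e^{-i\omega(a+ib)}|\le e^{\Gamma|b|}$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:mode}}

\begin{proof}
Put $w:=\omega/\sqrt n$. For $t\in\R$ and $c\in\Z_q$, define
\[
K(c\mid t):=\frac1q\sum_{|l|<n}\Big(1-\frac{|l|}n\Big)e^{il(2\pi c/q-wt)} .
\]
This is $1/q$ times a Fej\'er kernel, so $0\le K\le n/q$. Since $q>n$, summing over $c$ gives
\begin{equation}\label{eq:fejer}
\sum_cK(c\mid t)=1,\qquad\sum_cK(c\mid t)\,e^{\pm2\pi ic/q}=\Big(1-\frac1n\Big)e^{\pm iwt}.
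\end{equation}
Let $p(c):=\int K(c\mid t)\varphi(t)\,dt$. As $w^2\ge4\log n$,
\[
|q\,p(c)-1|\le2\sum_{l\ge1}e^{-l^2w^2/2}\le\frac1n .
\]

Draw samples $(a,b)$, and keep each with probability $\prod_j\big(q\,p(a_j)/(1+1/n)\big)$, until one is kept. Each trial succeeds with probability $(1+1/n)^{-n}\ge1/e$, and the kept vector $a$ has law $p^{\otimes n}$. Next, draw each $x_j$ independently from the density $K(a_j\mid t)\varphi(t)/p(a_j)$. This takes $O(n)$ expected rounds of rejection sampling from $\varphi$.

By Bayes' rule, $x\sim N(0,I_n)$, and given $x$ the $a_j$ are independent with laws $K(\cdot\mid x_j)$. In the planted case, the error $e$ is independent of $(a,x)$. So \eqref{eq:fejer} yields
\[
\E[e^{2\pi ib/q}\mid x]=\kappa_0\,e^{iw\langle s,x\rangle},\qquad\kappa_0:=(1-1/n)^n\,\E\,e^{2\pi ie/q}\ge\tfrac18 .
\]
In the null case, this conditional expectation is zero. Output $\zeta:=e^{2\pi ib/q}/\kappa_0$.
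\end{proof}

\section{Technical tools for the main theorems}\label{app:tools}

For $\rho>0$, let $P_v$ be the law of $(z,x,\rho F(z,\langle v,x\rangle))$ and let $P_0$ be the law of $(z,x,\rho|z|Z)$.

The first tool belongs to the hidden-direction framework of \cite{DKS}. Treating singular distributions by averaging their Hermite expansions over the direction is due to \cite{DKRS}; see \cite{DIKR} for labeled data. We give a full proof with exponential bounds.

\begin{proposition}[Tool \#1]\label{prop:query}
Let $v$ be uniform on the unit sphere of $\R^n$. For every Borel function $\psi$ with $|\psi|\le1$,
\[
\E_v\big|\E_{P_v}\psi-\E_{P_0}\psi\big|\le Ce^{-n/8}.
\]
\end{proposition}

\begin{proof}
By \eqref{eq:typical}, at a cost of $Ce^{-n}$ we may fix a typical $z$ and replace $F(z,u)$ by $|z|g(u/z)$. For $\ell\in(-1,1)$, put $\psi_\ell(x):=\psi(z,x,\rho|z|\ell)$ and define the measures
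\[
\mu_\ell:=\sum_{u:\,g(u/z)=\ell}\frac{\varphi(u)}{|\partial_u\,g(u/z)|}\,\delta_u,\qquad
\pi_\ell:=\mu_\ell-\nu(\ell)\varphi(u)\,du .
\]
Let $x^\perp$ be a standard Gaussian vector in $v^\perp$. Changing variables on each segment of $g$, the difference to be bounded equals $\int_{-1}^1\Delta_\ell(v)\,d\ell$, where
\[
\Delta_\ell(v):=\int\E\big[\psi_\ell(uv+x^\perp)\big]\,d\pi_\ell(u).
\]

Set $c_j(\ell):=\int h_j\,d\pi_\ell$. Apply Lemma~\ref{lem:equi} with $\chi=h_j\varphi$ and $\Phi=\sign c_j$ for $j\le n$. For the other $j$, use $\int|h_j|\varphi\le1$. This gives
\begin{equation}\label{eq:cj}
\int|c_j(\ell)|\,d\ell\le e^{-\Gamma^2}\quad(j\le n),\qquad\int|c_j(\ell)|\,d\ell\le2\quad(j>n).
\end{equation}
Let $m_j:=\E_v[v_1^{2j}]$. We claim that for almost every $\ell$,
\begin{equation}\label{eq:hermite}
\E_v|\Delta_\ell(v)|\le\sum_{j\ge0}|c_j(\ell)|\,m_j^{1/4}.
\end{equation}

To see this, let $Q_j$ be the order-$j$ Hermite coefficient tensor of $\psi_\ell$, so $\|Q_j\|_F\le1$. For $0<\theta<1$, let $\psi_\ell^\theta(x):=\E\,\psi_\ell(\theta x+\sqrt{1-\theta^2}\,x')$ with $x'\sim N(0,I_n)$. Then
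\[
\E\big[\psi_\ell^\theta(uv+x^\perp)\big]=\sum_j\theta^j\langle Q_j,v^{\otimes j}\rangle\,h_j(u).
\]
Cram\'er's inequality \cite[22.14.17]{AS} states that $|h_j(u)|\le2e^{u^2/4}$, and $\int e^{u^2/4}\,d|\pi_\ell|<\infty$ for almost every $\ell$. So the series may be integrated termwise. With $v'$ an independent copy of $v$,
\[
\E_v\langle Q_j,v^{\otimes j}\rangle^2=\langle Q_j\otimes Q_j,\E\,v^{\otimes2j}\rangle\le\|\E\,v^{\otimes2j}\|_F=\big(\E\langle v,v'\rangle^{2j}\big)^{1/2}=m_j^{1/2}.
\]
This proves \eqref{eq:hermite} with $\psi_\ell^\theta$ in place of $\psi_\ell$.

As $\theta\to1$, the functions $\psi_\ell^\theta$ converge boundedly to $\psi_\ell$ almost everywhere. Consider the measure of $uv+x^\perp$, where $u$ is weighted by $|\pi_\ell|$ and $v$ is uniform. It is finite and rotation invariant, and its radial part has a density. Thus it is absolutely continuous, and \eqref{eq:hermite} follows by dominated convergence.

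Finally,
\[
m_j=\prod_{i=0}^{j-1}\Big(1-\frac{n-1}{n+2i}\Big)\le\Big(1+\frac{2j}n\Big)^{-(n-1)/2}.
\]
Comparison with an integral gives $\sum_{j>n}m_j^{1/4}\le C\,3^{-n/8}$. Integrate \eqref{eq:hermite} over $\ell$ and use \eqref{eq:cj}. The result is at most $(n+1)e^{-\Gamma^2}+C\,3^{-n/8}\le Ce^{-n/8}$.
\end{proof}

The second tool is the core of both reductions. Rejection sampling is used in a similar role in \cite{BRST}. Here we combine it with a random choice of frequency, since the label is not periodic in $u$.

\begin{proposition}[Tool \#2]\label{prop:sampler}
Let $\Gamma=2\sqrt{n\log n}$. There is a polynomial-time procedure with the following property. It receives a typical $z$, numbers $\rho,\eta>0$ with $\rho|z|\le n^{-4}\eta$, and access to samples. Its output is within $Ce^{-n}$ of
\[
\begin{cases}
\big(x,\ \rho F(z,\langle s,x\rangle/\sqrt n)+\eta\xi\big)&\text{for planted samples with secret }s,\\
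\big(x,\ \rho|z|Z+\eta\xi\big)&\text{for null samples},
\end{cases}
\]
where $x\sim N(0,I_n)$.
\end{proposition}

\begin{proof}
By scaling, assume $\eta=1$ and put $\mu:=\rho|z|\le n^{-4}$. Write $u=\langle s,x\rangle/\sqrt n$. The reference label has density $p_0(y)=\E\,\varphi(y-\mu Z)$. Define
\[
\Phi_y(\ell):=\frac{\varphi(y-\mu\ell)}{p_0(y)}-1,\qquad H_y(u):=\Phi_y(g(u/z))\,W(u).
\]
Then $\E\,\Phi_y(Z)=0$. The density of the first target distribution with respect to the second is $1+\Phi_y(g_N(u/z))$. For $|y|\le2\sqrt n$, the derivative of $\log\varphi(y-\mu\ell)$ in $\ell$ has absolute value at most $3\mu\sqrt n$. Hence
\[
\|\Phi_y\|_\infty+\|\Phi_y'\|_\infty\le\Theta:=Cn^{-7/2}.
\]

\medskip\noindent
\underline{\textit{The spectrum of $H_y$}}: Fix $|y|\le2\sqrt n$. By Lemmas~\ref{lem:equi} and~\ref{lem:admissible},
\begin{equation}\label{eq:low}
|\widehat H_y(\omega)|\le\Theta e^{-\Gamma^2}\qquad\text{for }|\omega|\le\Gamma .
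\end{equation}
The function $g(u/z)$ has variation $2$ on each of its linear segments. Since $|z|\ge e^{-n}$, at most $CD(n+m)$ segments meet $\{|u|\le2\Gamma+m\}$ for each $m\ge0$. Outside this set, $W\le e^{-m^2/2}$. Also $\|W'\|_1\le2$ and $|g'|\le2D$. It follows that
\begin{equation}\label{eq:derivative}
\|H_y'\|_1\le C\Theta nD,\qquad\|H_y'\|_\infty\le C\Theta De^n .
\end{equation}
Put $\Omega:=e^{4n}$. By Cauchy--Schwarz, Plancherel and \eqref{eq:derivative},
\[
\int_{|\omega|>\Omega}|\widehat H_y|\le C\Omega^{-1/2}\|H_y'\|_2\le e^{-n}.
\]
Together with \eqref{eq:low} and Fourier inversion, this gives, uniformly in $u$,
\begin{equation}\label{eq:inversion}
H_y(u)=\frac1{2\pi}\int_{\Gamma\le|\omega|\le\Omega}\widehat H_y(\omega)e^{i\omega u}\,d\omega+O(e^{-n}).
\end{equation}

\medskip\noindent
\underline{\textit{The procedure}}: Let $\Lambda:=\log(\Omega/\Gamma)\le4n$. Repeat the following until acceptance.
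\begin{enumerate}
\item Draw $y$ from $p_0$, and draw $\omega$ from the density $1/(2\Lambda|\omega|)$ on $\{\Gamma\le|\omega|\le\Omega\}$.
\item Obtain $(x,\zeta)$ from Lemma~\ref{lem:mode} with frequency $\omega$.
\item Set $R:=\operatorname{Re}\big(\pi^{-1}\Lambda|\omega|\,\widehat H_y(\omega)\,\zeta\big)$ if $|y|\le2\sqrt n$, and $R:=0$ otherwise.
\item Accept $(x,y)$ with probability $(1+R)/2$.
\end{enumerate}
By \eqref{eq:derivative}, $|R|\le C\Lambda\|H_y'\|_1\le C\Theta n^2D=O(n^{-1/2}\log n)$. So step 4 is well defined, and each round accepts with probability at least $1/4$.

The number $\widehat H_y(\omega)$ is computable to polynomially many bits in polynomial time. Indeed, after discarding its Gaussian tails, $H_y$ consists of polynomially many explicit entire pieces. One approximates these by Taylor polynomials, which can be integrated against $e^{-i\omega u}$ in closed form.

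\medskip\noindent
\underline{\textit{Correctness}}: The law of $x$ in step 2 does not depend on $(y,\omega)$. Thus the proposed pair $(x,y)$ has the second target distribution and is independent of $\omega$. The accepted pair has density proportional to $1+\E[R\mid x,y]$ with respect to that distribution. For null samples, $\E[R\mid x,y]=0$, and we are done.

For planted samples, consider the event $\{|y|\le2\sqrt n,\ |u|\le\sqrt{2n}\}$. On it, \eqref{eq:inversion} gives $\E[R\mid x,y]=H_y(u)+O(e^{-n})$. On it we also have $g(u/z)=g_N(u/z)$ and $W(u)=1-O(e^{-n})$. Therefore
\[
1+\E[R\mid x,y]=1+\Phi_y(g_N(u/z))+O(e^{-n}).
\]
The complement of the event has probability $O(e^{-n})$ under both target distributions, and $|R|\le1$. So the two sides differ by $O(e^{-n})$ in $L^1$ of the second distribution. Normalizing changes this by at most a constant factor.
\end{proof}

The third tool extracts Gaussian noise from reference labels.

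\begin{proposition}[Tool \#3]\label{prop:noise}
Let $Z_1,\dots,Z_{n^{10}}$ be independent with density $\nu$. Then $\sum_iZ_i$ is within $Cn^9e^{-n}$ of $2n^4\xi+Y$, where $Y$ is independent of $\xi$ and can be sampled in polynomial time.
\end{proposition}

\begin{proof}
Let $\nu_1$ be the density of $N(0,\frac1{2n})$ conditioned on $[-1,1]$. It is within $2e^{-n}$ of the unconditioned Gaussian, and it is bounded by $0.6\sqrt n$. With $p:=1/(2\sqrt n)$, we have $p\nu_1\le0.3\le\nu$. So $\nu=p\nu_1+(1-p)\nu_2$ for an explicit probability density $\nu_2$.

Sample each $Z_i$ by first choosing its component. By Chernoff's bound, at least $8n^9$ of them use $\nu_1$, except with probability $e^{-n}$. Replace the first $8n^9$ of these by unconditioned Gaussians. Their sum has law $N(0,4n^8)$, whatever the choices of components were. Let $Y$ be the sum of the remaining variables.
\end{proof}

\section{Proof of Theorem~\ref{thm:sq}}\label{app:sq}

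\begin{proof}
Take $n:=\lfloor\sqrt k/36\rfloor$, $\Gamma:=3\sqrt n$ and $\rho:=n^{-4}$, so that $D=144n$. By Lemma~\ref{lem:size}, the network $f_v:=\rho F(z,\langle v,x\rangle)$ belongs to $\CF_{n+1,k}$. Also $k^{-3}\le\rho/10$. If $d>n+1$, the extra coordinates are independent of the label, and we average each query over them.

Consider an algorithm that makes at most $e^{n/20}$ queries of tolerance $\tau:=e^{-n/20}$, and fix its random bits. Answer every query with its expectation under $P_0$. Then the queries and the output $h$ do not depend on $v$. Append the query
\[
\psi_*:=\sign(h(X))\cdot\frac{y}{\rho\Gamma}\cdot\mathbf 1_{|y|\le\rho\Gamma}.
\]
By Proposition~\ref{prop:query}, Markov's inequality and a union bound, all of the answers are within $\tau$ of the expectations under $P_v$, except for a fraction $Ce^{-n/8+n/10}=o(1)$ of directions $v$.

Since $Z$ is symmetric, $\E_{P_0}\psi_*=0$. On the other hand, $f\cdot\sign h\ge|f|-2|f-h|$ pointwise. If $\|h-f_v\|_{L^2}\le\rho/10$, then \eqref{eq:mean} gives
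\begin{equation}\label{eq:correlation}
\E[f_v\cdot\sign h]\ge0.19\rho .
\end{equation}
As $|f_v|\le\rho|z|$, this implies $\E_{P_v}\psi_*\ge0.18/\Gamma>\tau$.

Thus for all but an $o(1)$ fraction of directions, the answers are valid and the output has error above $\rho/10$. Averaging over the random bits, there is a $v$ for which the algorithm fails with probability $1-o(1)$ against a valid oracle.
\end{proof}

\section{Proof of Theorem~\ref{thm:lwe}}\label{app:lwe}

\begin{proof}
Take $\Gamma:=2\sqrt{n\log n}$ and $\rho:=n^{-5}$. By Lemma~\ref{lem:size}, the network $f_s:=\rho F(z,\langle s,x\rangle/\sqrt n)$ belongs to $\CF_{d,k}$ for each $s\in\{\pm1\}^n$.

To generate an example, draw $z\sim N(0,1)$. If $z$ is typical, apply Proposition~\ref{prop:sampler} with $\eta=1$. Otherwise output anything. For planted samples, the example is within $Ce^{-n}$ of $(X,f_s(X)+\xi)$. For null samples, it is within $Ce^{-n}$ of $(X,\rho|z|Z+\xi)$. We use at most $T+n^{11}$ examples, so we may work with these ideal laws at a total cost of $o(1)$.

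Run the learner for at most $T$ steps to obtain $h$. Then average $y\cdot\sign(h(X))$ over $n^{11}$ fresh examples, and accept if the average exceeds $\rho/10$. Given $h$, the average has variance at most $2n^{-11}=o(\rho^2)$.

In the null case its mean is zero, because $y$ is symmetric given $X$. In the planted case the learner succeeds with probability at least $2/3$, and then the mean is at least $0.19\rho$ by \eqref{eq:correlation}. By Chebyshev's inequality, the advantage is at least $2/3-o(1)$. The last assertion follows from $n=k^{1/2-o(1)}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:bits}}\label{app:bits}

Take $\Gamma:=2\sqrt{n\log n}$, $L:=n^r$, $M:=n^{10}$ and $\sigma:=2^{-L}$. The choice of $r$ ensures $n\le B\le L/2$. For $1\le m\le L$, put $\rho_m:=2^{m-L}n^{-14}$. With independent uniform secrets $s_{m,i}\in\{\pm1\}^n$, define
\[
f(z,x):=\sum_{m=1}^L\sum_{i=1}^M\rho_m\,F\big(z,\langle s_{m,i},x\rangle/\sqrt n\big).
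\]
By Lemma~\ref{lem:size}, the width is at most $9nDLM\le k$. The total weight is at most $2n^{-14}M\cdot50nD^2\le1$. Hence $f\in\CF_{d,k}$.

Order the $LM$ summands by increasing $m$. For $0\le j\le LM$, let \emph{hybrid $j$} be the source of examples $(X,y)$ obtained from $y=f(X)+\sigma\xi$ as follows. Each of the first $j$ summands is replaced by $\rho_m|z|Z$, with a fresh $Z$ for every summand and every example. The remaining secrets are drawn once and then kept fixed.

\subsection{Simulating consecutive hybrids}

\begin{lemma}\label{lem:hybrid}
Let $1\le j\le LM$. Given the secrets of the summands after the $j$-th, we can generate examples in polynomial time from LWE samples, with error $\poly(n)e^{-n}$ each. They come from hybrid $j-1$ in the planted case, and from hybrid $j$ in the null case.
\end{lemma}

\begin{proof}
Draw $z$, which we may assume to be typical. Let the $j$-th summand have amplitude $\rho_m$. We first find a Gaussian summand $\eta\xi$ of the label, common to both hybrids, with $\rho_m|z|\le n^{-4}\eta$.

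If $m=1$, take $\eta:=\sigma$. This works because $\rho_1|z|\le2n^{-13}\sigma$. If $m\ge2$, then all $M$ summands of amplitude $\rho_{m-1}$ have been replaced in both hybrids. By Proposition~\ref{prop:noise}, their sum may be taken to be $\rho_{m-1}|z|(2n^4\xi+Y)$. So we take $\eta:=2n^4\rho_{m-1}|z|=n^4\rho_m|z|$.

Proposition~\ref{prop:sampler} now produces $x$, together with the sum of $\eta\xi$ and the $j$-th summand. That summand is the true one, with the LWE secret, in the planted case. It is the replaced one in the null case. It remains to add the other terms. The later summands are known functions of $(z,x)$. The earlier summands and any leftover noise can be sampled directly given $z$.
\end{proof}

\subsection{Separating the extreme hybrids}

\begin{lemma}\label{lem:test}
The learner of Theorem~\ref{thm:bits} yields a test, running in time $T\cdot\poly(n)$, that accepts hybrid $0$ with probability at least $2/3-o(1)$ and hybrid $LM$ with probability $o(1)$.
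\end{lemma}

\begin{proof}
In the first model, add Gaussian noise to the training labels to raise the noise level from $\sigma$ to $2^{-B}$.

In the second model, round the training labels to multiples of $2^{-B}$, and accept at once if one of them lies within $n\sigma$ of a rounding threshold. (Removing small noise by rounding is the idea of \cite{BPR}.) In hybrid $0$, all noise terms are smaller than $n\sigma$ with probability $1-o(1)$. So either the test accepts at once, or the learner receives exactly the rounded values of $f$.

In both models, run the learner for at most $T$ steps to obtain $h$. Accept if at least half of $n$ fresh examples satisfy $|y-h(X)|\le\rho_L$.

In hybrid $0$, a successful learner has $\|h-f\|_{L^2}\le\rho_L/10$. Then $|f(X)-h(X)|\le\rho_L/2$ with probability at least $24/25$, and $\sigma=o(\rho_L)$. Hence the test accepts with probability at least $2/3-o(1)$.

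In hybrid $LM$, apply Proposition~\ref{prop:noise} to the summands of amplitude $\rho_L$. Up to a total error $o(1)$ over all examples, each label contains a Gaussian summand of standard deviation $2n^4\rho_L|z|=2n^{-10}|z|$. Given $X$, this summand is independent of the rest of the label. So a fresh example satisfies $|y-h(X)|\le\rho_L$ with probability $o(1)$.

Moreover, this standard deviation is at least $2^{-B}$, except with probability $n^{10}2^{-B}$. When it is, $y\bmod2^{-B}$ has density at most $C2^B$. Thus some training label is close to a threshold with probability at most
\[
T\big(n^{10}2^{-B}+Cn\sigma2^B\big)+o(1)=o(1),
\]
where we used $n\le B\le L/2$ and $T\le2^{n/4}$. So the test accepts with probability $o(1)$.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem~\ref{thm:bits}]
Choose $j\in\{1,\dots,LM\}$ uniformly, and draw the secrets of the summands after the $j$-th. Run the test of Lemma~\ref{lem:test} on examples generated by Lemma~\ref{lem:hybrid}. The acceptance probabilities telescope over $j$. Therefore the advantage is at least
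\[
\frac{2/3-o(1)}{LM}-T\poly(n)\,e^{-n}\ge\tfrac12\,n^{-r-10},
\]
and the running time is $T\cdot\poly(n)$.
\end{proof}

\end{document}
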